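# Supersingular Curves and Superrigidity of Lattices in SU(2,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r$ we exhibit cocompact lattices in $SU(2,1)$ all of whose complex representations of dimension at most $r$ are algebraic, up to a representation with finite image. The lattices come from cubic division algebras. The proof takes place on the reduction of the ball quotient at a prime ramified in the centre of the algebra.

## Courbes supersingulières et superrigidité des réseaux de SU(2,1)

**Résumé.** Pour tout $r$, nous donnons des réseaux cocompacts de $SU(2,1)$ dont toute représentation complexe de dimension au plus $r$ est algébrique, à une représentation d'image finie près.

**Version française abrégée.** Soient $E$ un corps quadratique imaginaire, $p$ un nombre premier impair ramifié dans $E$, et $G$ le groupe spécial unitaire d'une algèbre à division de degré 3 sur $E$, avec $G(\mathbb R)=SU(2,1)$. Soit $\Gamma$ un groupe de congruence dont le niveau en $p$ est le parahorique de quotient réductif $SL(2,\mathbb F_p)$.

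*Théorème principal.* Si $p>4r^2$, toute représentation de $\Gamma$ dans $GL(r,\mathbb C)$ est le produit d'une représentation algébrique de $G$ et d'une représentation d'image finie, qui commutent entre elles.

La surface $B^2/\Gamma$ a bonne réduction en $p$, et son lieu supersingulier est un diviseur ample formé de droites projectives. Un revêtement ayant bonne réduction provient donc d'un groupe $S$-arithmétique de rang deux. Un revêtement sauvage de petit rang fournirait une 1-forme multiforme fermée sur la fibre spéciale, et nous montrons qu'il n'en existe pas.

## 0. Main Theorem

Irreducible lattices of higher rank are superrigid by Margulis [M], and so are the lattices in $Sp(n,1)$ and $F_4^{-20}$, by Corlette [C] and Gromov–Schoen [GS]. In $SO(n,1)$ and $SU(n,1)$ many lattices are not [JM], [DM], [Kaz]. The natural candidates for superrigidity in $SU(2,1)$ are the congruence lattices attached to division algebras, whose ball quotients have $b_1=0$ and Picard number one [Rog].

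Reznikov [Re] proved superrigidity in $SL(3,\mathbb C)$ for ball quotient surfaces with these two properties, assuming that the tautological bundle generates the Picard group modulo torsion. He also asked for a $p$-adic counterpart. Klingler [K1] and Yeung [Y] treated non-archimedean fields, still in dimension three, and deduced that fake projective planes are arithmetic. For Kottwitz lattices in $SU(n,1)$ with $n+1$ prime, Klingler [K2] proved that all representations of dimension at most $n-1$ are rigid.

In all these results the dimension of the representation is bounded by that of the natural one. We remove this restriction for lattices in $SU(2,1)$.

Let $E$ be an imaginary quadratic field and $D$ a central division algebra of degree 3 over $E$ with an involution of the second kind. Let $G=SU(D)$, and suppose $G(\mathbb R)\cong SU(2,1)$. Such algebras exist for every $E$.

Let $p$ be an odd prime ramified in $E$, and $\pi$ a uniformizer of $E_p$ with $\bar\pi=-\pi$. Then $G(\mathbb Q_p)$ is the special unitary group of a hermitian space of dimension three over $E_p$. Its tree is $(p+1)$-regular and has vertices of two kinds. These are the self-dual lattices and the *almost $\pi$-modular* lattices, that is, those with $\pi M^\vee\subset M\subset M^\vee$ and $M^\vee/M$ of length two.

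Let $P$ be the stabilizer of an almost $\pi$-modular lattice; its reductive quotient is $SL(2,\mathbb F_p)$. For an arbitrary compact open subgroup $U\subset G(\mathbb A_f^p)$ put
$$\Gamma=G(\mathbb Q)\cap(P\times U).$$
This is a cocompact lattice in $SU(2,1)$, torsion-free for small $U$.

**Main Theorem.** *Suppose $p>4r^2$. Let $\kappa$ be a field of characteristic different from $p$, and let $\rho:\Gamma\to GL(r,\kappa)$ be any representation.*

1. *If $\operatorname{char}\kappa=0$, then $\rho(\gamma)=\varphi(\gamma)\nu(\gamma)$, where $\varphi$ is an algebraic representation of $G$ and $\nu$ is a representation of $\Gamma$ with finite image commuting with $\varphi$.*
2. *If $\operatorname{char}\kappa>0$, then $\rho(\Gamma)$ is finite.*

Taking $E=\mathbb Q(\sqrt{-p})$ with $p$ large, we get smooth compact ball quotient surfaces whose fundamental groups are superrigid up to any prescribed dimension. In these dimensions, every representation over a non-archimedean local field of characteristic different from $p$ is bounded. The bound on $r$ does not depend on $U$, and no hypothesis on the Picard group is needed.

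The proof also gives a statement valid in every dimension.

**Complement.** *The condition $p>4r^2$ can be dropped if $\rho(\Gamma)\subset GL(r,C)$ for a finitely generated ring $C\subset\kappa$ having a maximal ideal $\mathfrak m\not\ni p$ such that the image of $\Gamma$ in $GL(r,C/\mathfrak m)$ has order prime to $p$.*

For instance, every normal subgroup of $\Gamma$ of index prime to $p$, congruence or not, has $b_1=0$. Otherwise one could induce to $\Gamma$ an infinite unipotent representation over $\mathbb Z$ and contradict the Complement.

We do not obtain a single lattice which is superrigid in all dimensions, and we do not settle Rogawski's arithmeticity conjecture, stated in [Re].

The proof replaces Higgs bundles by reduction modulo $p$. The ball quotient has good reduction there, and its supersingular locus is an ample divisor made of projective lines. This forces covers with good reduction to come from a lattice of rank two. The idea of relating covers to an $S$-arithmetic group through the supersingular locus goes back to Ihara's work on curves [I]. Covers with bad reduction are excluded by studying their refined Swan conductors.

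## 1. Computations on the supersingular locus

**1.1. The model.** Suppose $\rho$ agrees with an algebraic representation $\varphi$ on a normal subgroup of finite index. By Zariski density, $\nu=\varphi^{-1}\rho$ then commutes with $\varphi$ and is a representation with finite image. So we may shrink $U$ freely.

Let $P_1$ be the stabilizer of a self-dual neighbour of our vertex, and $P_0=P\cap P_1$. Replacing $P$ by $P_0$, $P_1$ and $G(\mathbb Q_p)$ in the definition of $\Gamma$ gives groups $\Gamma_0$, $\Gamma_1$ and $\Delta$. By strong approximation and [Se, Ch. I, §4],
$$\Delta=\Gamma*_{\Gamma_0}\Gamma_1. \tag{1}$$

Let $X,X_0,X_1$ be the quotients of the ball by $\Gamma,\Gamma_0,\Gamma_1$. For suitable small $U$ they are connected components of Shimura varieties for the group of unitary similitudes. These parametrize abelian varieties of dimension 9 with an action of an order in $D$ [Ko].

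Fix an isomorphism $\mathbb C\cong\mathbb C_p$ compatible with $E$. Let $\breve E$ be the completed maximal unramified extension of $E_p$, with residue field $k=\overline{\mathbb F}_p$. The letter $K$ denotes a finite extension of $\breve E$, enlarged when necessary, and $R$ is its ring of integers. We use three known facts.

**(a)** $X$ has a smooth projective model $\mathcal X$ over $R$, with connected special fibre $\bar X$. Smoothness is Richarz's theorem on the local model at an almost $\pi$-modular lattice [A, Prop. 4.16], together with [RZ]. Projectivity holds because $D$ is a division algebra. The universal abelian scheme $\mathcal A$ extends to $\mathcal X$. Its $p$-divisible group is $H^3$, where $H$ has height 6, dimension 3 and an action of $\mathcal O_{E_p}$.

**(b)** The supersingular locus $S\subset\bar X$ is nonempty, by [KMS] and the transitivity of prime-to-$p$ Hecke operators on components. By [RZ, Ch. 6], the completion of $\mathcal X$ along a connected component of $S$ is $\Lambda\backslash\mathcal N$. Here $\mathcal N$ is the height zero part of the Rapoport–Zink space, and $\Lambda$ is a discrete group acting freely. We shall see that $S$ is connected.

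Let $T\subset X$ be the tube of $S$. The uniformization is compatible with the level at $p$. Thus the preimage $T_0$ of $T$ in $X_0$ is also the preimage of an open set $T_1\subset X_1$, and $T\leftarrow T_0\to T_1$ is the quotient by $\Lambda$ of an equivariant diagram $\mathcal N^{rig}\leftarrow\mathcal N_0\to\mathcal N_1$.

**(c)** The reduced scheme of $\mathcal N$ is described in [W]; see also [GH]. The rational Dieudonné module of a supersingular $H$ is a hermitian space of dimension three over $\breve E$. It carries a semilinear isometry $\tau$, a unit multiple of $\pi V^{-1}$, whose fixed lattices form a $(p+1)$-regular subtree of the tree of this space.

The $k$-points of $\mathcal N$ are the almost $\pi$-modular lattices $M$ at distance at most 2 from $\tau M$. Such an $M$ is adjacent to a $\tau$-fixed self-dual lattice $L$. If $M=\tau M$, we call the point *special*.

For each such $L$, the isotropic lines $l\subset L/\pi L$ form a conic. Let $M(l)\subset L$ be the preimage of $l^\perp$. The formulas
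$$M=\tau M(l),\qquad VM=\pi M(l) \tag{2}$$
define a closed embedding of the conic in $\mathcal N$, a family of Moret-Bailly type [MB]. Thus $\mathcal N_{red}$ is a union of projective lines meeting at special points, and their incidence graph is the fixed tree.

We shrink $U$ so that nontrivial elements of $\Lambda$ move every vertex by more than 4. Then each component $F$ of $S$ is a smooth rational curve containing $p+1$ special points, and each special point lies on $p+1$ components.

**1.2. Lemma.** *The components through a special point have distinct tangents, and $F^2=-(3p-1)$ for each component $F$.*

*Proof.* Let $M_0$ be a special point. By Grothendieck–Messing theory, a tangent vector at $M_0$ is determined by the variation of the Hodge filtration. This variation is a homomorphism $\pi M_0/pM_0\to M_0/\pi M_0$.

In the family (2), the module $M$ depends on $l$ through Frobenius, so it is constant to first order, while $VM=\pi M(l)$ moves inside $\pi L$. The tangent vector to the conic is therefore a nonzero homomorphism with image $\pi L/\pi M_0$. Different lattices $L$ give different images.

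The line bundle $VL/VM\cong L/M(l)\cong l^\vee$ has degree 2 on $F$, and $L/M$ is its Frobenius pullback. From
$$[M/VM]=[L/VL]+[VL/VM]-[L/M]$$
we get $\deg\operatorname{Lie}H|_F=2-2p$. So the Hodge bundle $\lambda=\det(\operatorname{Lie}\mathcal A)^\vee$ has degree $6(p-1)$ on $F$.

By the Kodaira–Spencer isomorphism, $\lambda$ is numerically equivalent to twice the canonical class on $X$, hence on $\bar X$. Thus $K_{\bar X}\cdot F=3(p-1)$, and adjunction gives $F^2$. ∎

In particular
$$S\cdot F\ge p(p+1)-(3p-1)=(p-1)^2. \tag{3}$$

**1.3. Lemma.** *The divisor $S$ is ample, and hence connected.*

*Proof.* By (3) and Nakai's criterion, it suffices to show that every complete curve meets $S$.

Outside $S$ the slopes of $H$ are $s,\frac12,1-s$ with $s<\frac12$. Each slope part has dimension one over $\breve E$, hence height two, so $s=0$. On a smooth complete curve mapping to $\bar X\setminus S$, the group $H$ is therefore an extension of three groups: a multiplicative one, an étale one, and a supersingular one of height two. Each has torsion Hodge bundle. So $\lambda$ has degree zero on the curve, and the map is constant because $\lambda$ is ample. ∎

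Consider a rational 1-form defined over a finite separable extension of $k(\bar X)$. Call it *integral* if, along every prime divisor of $\bar X$, its coefficients in a local basis of $\Omega^1_{\bar X}$ are integral over the local ring. The same then holds at every point, since $\bar X$ is normal.

**1.4. Lemma.** *Let $p>4r^2$. There is no nonzero closed integral 1-form defined over a separable extension of $k(\bar X)$ of degree at most $r$.*

*Proof.* Suppose there is one, with conjugates $\omega_1,\dots,\omega_N$, where $N\le r$. The product $\Sigma=\omega_1\cdots\omega_N$ is a nonzero global section of $\operatorname{Sym}^N\Omega^1_{\bar X}$. Let $\mu$ be its multiplicity at a special point $x$. We first show that
$$\mu\ge p/r-1. \tag{4}$$

Take local coordinates $u,w$ at $x$. Let $\Sigma_0(u,w;du,dw)$ be the part of $\Sigma$ whose coefficients are homogeneous of degree $\mu$. The pullback of $\Sigma$ to any component of $S$ vanishes, since $\mathbb P^1$ has no pluricanonical forms. Hence the binary form $\Sigma_0(u,w;u,w)$, of degree $\mu+N$, vanishes on the $p+1$ tangent directions of Lemma 1.2. If this form is nonzero, then $\mu+N\ge p+1$, and (4) follows.

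Suppose it is zero. Write $\omega_i=f_i\,du+g_i\,dw$ and $h_i=uf_i+wg_i$. Extend the valuation $\operatorname{mult}_x$ to a valuation $v$ of a field containing all the $f_i,g_i$, and put $m_i=\min(v(f_i),v(g_i))$. Then $m_i\ge0$ by integrality, and $\sum m_i=\mu$. Our assumption says that $v(\prod h_i)>\mu+N$. So $v(h_i)>m_i+1$ for some $i$.

The completion of $k(\bar X)$ at $v$ is $k(z)((u))$, with $z=w/u$. Since $r<p$, the elements $f_i,g_i$ lie in $k(z)^{sep}((u^{1/e}))$ for some $e\le r$. On this field, $\partial_u$ and $\partial_w$ lower valuations by at most one. The operator $\theta=u\partial_u+w\partial_w$ multiplies a term of degree $m$ in $u$ by $m$.

As $\omega_i$ is closed,
$$\partial_uh_i=(1+\theta)f_i,\qquad \partial_wh_i=(1+\theta)g_i .$$
Both left sides have valuation greater than $m_i$. Hence $1+m_i$ vanishes in $k$, that is, $p$ divides the positive integer $e(m_i+1)$. So $\mu\ge m_i\ge p/r-1$, which proves (4).

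Now let $j_F$ be the order of vanishing of $\Sigma$ along $F$, and choose $F$ with $j=j_F$ minimal. By Lemma 1.2, $\Omega^1_{\bar X}|_F$ is an extension of $\mathcal O(-2)$ by $\mathcal O(3p-1)$. So line subsheaves of $\operatorname{Sym}^N\Omega^1_{\bar X}|_F$ have degree at most $r(3p-1)$.

Divide $\Sigma$ by the equation of the divisor $\sum j_{F'}F'$ and restrict to $F$. The result is nonzero, so by (3)
$$j(p-1)^2\le\Big(\sum j_{F'}F'\Big)\cdot F\le r(3p-1).$$
Since $p>4r^2$, this forces $j=0$. Thus $\Sigma$ itself gives a nonzero section of $\operatorname{Sym}^N\Omega^1_{\bar X}|_F$. By (4) it vanishes to order at least $p/r-1$ at each of $p+1$ points. Therefore
$$(p+1)(p/r-1)\le r(3p-1)<3r(p+1).$$
This gives $p<3r^2+r\le4r^2$, a contradiction. ∎

## 2. Covers and their reduction

A homomorphism from $\Gamma$ to a finite group $Q$ determines a $Q$-torsor $Y\to X$, defined over some $K$. Let $\mathcal Y$ be the normalization of $\mathcal X$ in $Y$.

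**2.1. Lemma.** *If $Z\to X_K$ is finite étale and $Z$ is connected, then the preimage of $T$ in $Z$ is connected.*

*Proof.* Let $\mathcal Z$ be the normalization of $\mathcal X$ in $Z$. Its special fibre has pure dimension two. It is connected in codimension one, by the connectedness theorems of Zariski and Grothendieck [SGA2, XIII].

By Lemma 1.3, the preimage of $S$ in each irreducible component of this fibre is connected, and it meets every curve along which two components intersect. So the whole preimage of $S$ is connected. The tube of a connected closed subset of a normal model is connected [dJ, §7.4]. ∎

**2.2. Lemma.** *If $\mathcal Y\to\mathcal X$ is étale, then the homomorphism $\Gamma\to Q$ extends to $\Delta$.*

*Proof.* The scheme $\mathcal N_{red}$ is a tree of projective lines, so its finite étale covers split. Hence $\mathcal Y$ becomes trivial on $\mathcal N$, and $Y|_T$ is the torsor attached to a homomorphism $\Lambda\to Q$. By (b), the same homomorphism defines a torsor on $T_1$, and the two torsors agree on $T_0$. So the pullback $Y_0$ of $Y$ to $X_0$ has, over the tube, a descent datum for the finite étale map $X_0\to X_1$.

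Let $Y',Y''$ be two torsors on a finite étale cover $Z$ of $X$. Applying Lemma 2.1 to the components of $\operatorname{Isom}(Y',Y'')$, we see that any isomorphism between them over the preimage of $T$ extends uniquely to $Z$.

With $Z=X_0\times_{X_1}X_0$, this extends the descent datum. The cocycle condition follows from uniqueness. Thus $Y_0$ descends to $X_1$, which means that $\Gamma_0\to Q$ extends to $\Gamma_1$. Now use (1). ∎

**2.3. Wild ramification.** By Epp's theorem [E] we may enlarge $K$ so that the special fibre of $\mathcal Y$ is reduced. Let $\mathcal L$ be the completion of the function field of $\mathcal X$ at the generic point of $\bar X$. Let $\mathcal L'/\mathcal L$ be the local extension at a point of $\mathcal Y$ above it, and $I\subset Q$ its inertia group. The ramification index is one, so $I$ is a $p$-group. If $I=1$, then $\mathcal Y\to\mathcal X$ is étale, by purity of the branch locus.

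Suppose $I$ is abelian and nontrivial. Choose étale coordinates $t=(t_1,t_2)$ on an open subset of $\mathcal X$ meeting $\bar X$. The tautological point $g\in X(\mathcal L)$ is the centre of polydiscs $\mathbb D(s)=\{|t-t(g)|\le s\}$, for $s<1$. We take them over the completed algebraic closure of $\mathcal L$. Ramification theory provides an element $a$ of the maximal ideal of $R$ with the following properties.

**(R1)** The cover $Y$ splits over $\mathbb D(s)$ for $s<|a|$. Over $\mathbb D(|a|)$ it does not split, but it has étale reduction. This reduction is a torsor over the affine plane with coordinates $\xi=(t-t(g))/a$.

**(R2)** Each character $\chi$ of $I$ induces on this plane the Artin–Schreier sheaf of a linear form $\langle\omega_\chi,\xi\rangle$. The covector $\omega_\chi$ is a closed 1-form, possibly zero, defined over the residue field of $\mathcal L'^{\,I}$. The assignment $\chi\mapsto\omega_\chi$ is equivariant for $\operatorname{Gal}(\mathcal L'/\mathcal L)$.

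These statements are obtained from the literature as follows. Abbes and Saito define the breaks of $\mathcal L'/\mathcal L$ by the splitting of tubular neighbourhoods [AS1]. For the embedding given by the generically smooth $R$-scheme $\mathcal Y$, these neighbourhoods are the preimages of the $\mathbb D(s)$. The logarithmic and non-logarithmic neighbourhoods agree, because a uniformizer $\varpi$ of $K$ is also one of $\mathcal L'$. So $|a|$ is the radius corresponding to the largest break.

At that radius the reduction is étale, and each character is given by a linear form, its refined Swan conductor [AS2], [Sa]. For characters, this conductor coincides with Kato's [KS]. Thus $a=\varpi^n$ for an integer $n$. If $\chi$ has the largest conductor, write its refined Swan conductor as $\varpi^{-n}(\alpha+\beta\, d\log\varpi)$. Then $\omega_\chi$ is a fixed constant multiple of $\alpha$, and $d\alpha=0$; see [Ka] and [BN, Lemma 2.17]. For the other characters $\omega_\chi=0$.

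The next lemma rests on a form of Dwork's transfer principle.

**2.4. Lemma.** *The forms $\omega_\chi$ are integral.*

*Proof.* Let $\operatorname{Spec}A\subset\mathcal X$ be any affine open set meeting $\bar X$ and having étale coordinates $t$. Let $B$ be the integral closure of $A$ in $Y$. The divided derivatives $\partial^{[J]}$ with respect to $t$ act on $B[1/p]$.

By (R1), each branch of an element $f\in B$ is analytic on $\mathbb D(s)$ for $s<|a|$, and it is bounded by 1 there. By Cauchy's inequality, $a^{|J|}\partial^{[J]}f$ is integral at the generic points of the special fibre. Since $B$ is normal, this element belongs to $B$. Taylor expansion therefore gives a ring homomorphism
$$B\to\hat B[[\xi]],\qquad f\mapsto\sum_J a^{|J|}(\partial^{[J]}f)\,\xi^J, \tag{5}$$
where $\hat B$ is the $p$-adic completion. It sends $A$ into the ring $\hat B\langle\xi\rangle$ of restricted power series.

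Pull $Y$ back along $A\to\hat B\langle\xi\rangle$, and let $W$ be the normalization of $\hat B\langle\xi\rangle$ in the resulting torsor. The map (5) trivializes this torsor over $\hat B[[\xi]][1/p]$. The ring $\hat B\langle\xi\rangle$ is excellent, so normalization commutes with $\xi$-adic completion. Hence $W$ is étale along the whole zero section $\xi=0$.

Take a prime divisor of $\bar X$ meeting $\operatorname{Spec}A$. Extend its valuation, in any way, to a sufficiently large finite extension of the residue field of $\mathcal L'$, and let $O$ be the valuation ring. Then $\hat B$ maps to $O$, and $W$ induces an étale torsor on a neighbourhood of the zero section of $\mathbb A^2_O$.

On the generic fibre this torsor is the reduction described in (R1). If $\omega_\chi\ne0$, the cover $y^p-y=\langle\omega_\chi,\xi\rangle$ is a quotient of one of its components. So this cover is unramified at the generic point of the closed fibre of $\mathbb A^2_O$. A pole in the coefficients of $\omega_\chi$ would make it ramified there, since a nonzero linear form is not a $p$-th power. Hence the coefficients lie in $O$. ∎

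## 3. Proof of the Main Theorem

Let $C\subset\kappa$ be a finitely generated ring with $\rho(\Gamma)\subset GL(r,C)$. Choose a maximal ideal $\mathfrak m$ of $C$ with residue characteristic $\ell\ne p$. In the situation of the Complement, take the given $C$ and $\mathfrak m$.

For $j\ge1$, let $\rho_j:\Gamma\to Q_j=GL(r,C/\mathfrak m^j)$ be the reduction of $\rho$. Let $I_j$ be the inertia group of the corresponding torsor, as in 2.3. The kernel of $Q_j\to Q_1$ is an $\ell$-group, so the $p$-group $I_j$ maps isomorphically onto a conjugate of $I_1$.

**Case 1: $I_1=1$.** Then all the $I_j$ are trivial. By purity and Lemma 2.2, each $\rho_j$ extends to $\Delta$. The group $\Delta$ is finitely generated, so these extensions form an inverse system of nonempty finite sets. Hence $\rho$ extends to a homomorphism $\Delta\to GL(r,\hat C)$, where $\hat C$ is the $\mathfrak m$-adic completion.

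By flatness, $C$ embeds in the quotient of $\hat C$ by a minimal prime. So $\rho$ extends to a representation of $\Delta$ over a field containing $C$.

Now $\Delta$ is an $S$-arithmetic subgroup of the simply connected group $G$ for the set of places $\{\infty,p\}$, and
$$\operatorname{rank}_{\mathbb R}G+\operatorname{rank}_{\mathbb Q_p}G=2 .$$
By Margulis' theorem [M, Ch. VIII, Theorem B], a representation of $\Delta$ in positive characteristic has finite image. In characteristic zero it is the product of an algebraic representation $\varphi$ of $G$ and a commuting representation with finite image. In the latter case $\varphi$ agrees with $\rho$ on a Zariski dense subgroup of $\Gamma\subset G(\mathbb Q)$, so it is defined over $\kappa$. Restricting to $\Gamma$ gives both assertions of the theorem.

This also proves the Complement, whose hypothesis forces $I_1=1$.

**Case 2: $I_1\ne1$.** We may replace $Q_1$ by the image of $\rho_1$. The degrees of the irreducible representations of a $p$-group over $\overline{\mathbb F}_\ell$ are powers of $p$. Since $p>r$, the group $I_1\subset GL(r,\overline{\mathbb F}_\ell)$ is therefore abelian and acts through characters $\chi_1,\dots,\chi_r$. These characters generate its dual group.

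By (R1) and (R2), some $\omega_{\chi_i}$ is nonzero, since otherwise the torsor would split over $\mathbb D(|a|)$. The group $\operatorname{Gal}(\mathcal L'/\mathcal L)$ normalizes $I_1$ inside $GL(r,\overline{\mathbb F}_\ell)$, so it permutes the $\chi_i$. Hence $\omega_{\chi_i}$ is defined over a separable extension of $k(\bar X)$ of degree at most $r$. It is closed by (R2) and integral by Lemma 2.4. This contradicts Lemma 1.4, so Case 2 does not occur. ∎
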